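\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\newtheorem{sremark}[stheorem]{Remark}
\numberwithin{equation}{section}

\def\GG{\mathbb{G}}
\def\AA{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\TT{\mathrm{T}}
\def\sm{\smallskip}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\scd}{scd}

\title[$R$-equivalence on classical groups]{$R$-equivalence on reductive groups\\ of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $R$-equivalence is trivial on every spinor group $\Spin(A,\sigma)$ over a field of characteristic $\neq 2$ and cohomological $2$-dimension $\leq 2$. In characteristic $\neq 2$, this settles for all classical types the conjecture that $H(k)/R=1$ for simply connected groups $H$ in dimension $\leq 2$. A flasque resolution then computes $G(k)/R$. Over any field of characteristic $\neq 2$, we show that $G(k)/R$ is nilpotent of class $\leq 2$ for every reductive group $G$ of classical type. It is commutative, except possibly when $G$ has a factor in one family of type $D_{2m+1}$.
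\end{abstract}

\maketitle

\section{Introduction}

A flasque resolution $1\to F\to\widetilde G\to G\to 1$ of a reductive group over a field $k$ gives a homomorphism $G(k)/R\to H^1(k,F)$ \cite{CT}. This paper is about the part of $G(k)/R$ that this map does not see.

Suppose first that $k$ has separable dimension $\leq 2$ and that $G$ is semisimple. Gille \cite[Theorem 4.3]{G4} obtained an exact sequence
\begin{equation}\label{seq}
D\widetilde G(k)/R\to G(k)/R\to H^1(k,F)\to 1 ,
\end{equation}
where $D\widetilde G$ is semisimple and simply connected. The left term is expected to vanish ({\it loc.\ cit.}; see also \cite[Conjecture 9.5.2]{G3}). This is known under additional hypotheses on $k$, which include the equality of index and exponent \cite{CTGP,CT}. \v Cesnavi\v cius \cite{Ce} recently completed the isotropic case. The crux of his paper is the index $E_{7,1}^{66}$, whose anisotropic kernel is a spinor group of type $D_6$. Among classical groups, the case left is that of anisotropic spinor groups attached to algebras of arbitrary index. Our first result (Theorem \ref{thm_spin}) deals with it:

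\sm
{\it If $\mathrm{char}(k)\neq 2$ and $\cd_2(k)\leq 2$, then $\Spin(A,\sigma)(k)/R=1$ for every central simple $k$-algebra $A$ of degree $\geq 3$ with an orthogonal involution $\sigma$.}
\sm

\noindent Hence $G(k)/R\cong H^1(k,F)$ in all classical types (Corollary \ref{cor_flasque}).

Over an arbitrary field, it is an old question whether $G(k)/R$ is always commutative; see \cite{V,G2} for background. For classical groups, commutativity follows from the known computations in the simply connected case \cite{V,CM1,CM2} and in the adjoint case \cite{M2}. These computations do not decide the question for a general reductive group, because one must also control commutators of elements that do not lift to the simply connected cover. Our second result (Theorem \ref{thm_comm}) is the following:

\sm
{\it If $\mathrm{char}(k)\neq2$ and $G$ is reductive of classical type, then the commutator subgroup of $G(k)/R$ is central and killed by $2$. It is trivial unless $G$ has a factor of type $D_n$, with $n\geq5$ odd, attached to an algebra of index $2$.}
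\sm

We do not know whether this exception is needed. We also do not settle either question for anisotropic groups of type ${}^{3,6}D_4$, $E_6$, $E_7$ or $E_8$.

Both proofs use transfers on a quotient of a rational group. This idea is due to Chernousov and Merkurjev \cite{CM1,CM2}. Sections 2 and 3 give a version of their construction which is valid for algebras of any index. The new step for the first theorem is a descent along a conic (Proposition \ref{prop_conic}). For the second theorem, we study the squaring map. For quadratic forms we adapt a construction of Scavia \cite{Sc}.

\medskip

\noindent{\bf Conventions and notation.}
All fields have characteristic $\neq 2$, and reductive groups are connected. We write $RG(k)$ for the subgroup of $R$-trivial elements of $G(k)$. \emph{Classical type} means that all absolutely almost simple factors have type $A$, $B$, $C$ or non-trialitarian $D$. We follow \cite{KMRT} for algebras with involution. The groups $\mathrm O^+$, $\mathrm{Sp}$ and $\mathrm U$ are rational by the Cayley transform.

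Over a finite field, a simply connected group $H$ is quasi-split and $H(k)/R=1$, so that our theorems are clear. We therefore assume that $k$ is infinite. For $G$ reductive, $RG(k)$ is then Zariski dense in $G$, since $G$ is unirational.

\section{Transport}\label{sec_transport}

We fix an exact sequence of $k$-groups
$$
1\to H\to\Gamma\xrightarrow{\ \nu\ }S\to 1,
$$
where $H$ is semisimple, $S$ is a torus and $\Gamma$ is a $k$-rational variety. We put
$$
M(k)=\Gamma(k)/RH(k).
$$
The kernel of $\nu:M(k)\to S(k)$ is $H(k)/R$. The group $M(k)$ is commutative, because the commutator map sends the rational variety $\Gamma\times\Gamma$ to $H$.

In this section, $U$ denotes either a nonempty open subset of an affine space or a smooth connected affine $k$-group which is $k$-rational. Any two points of $U(k)$ are directly $R$-equivalent; in the second case, one translates them into a rational chart. Consequently, a morphism from an open subset $V\subset U$ to $H$ maps $V(k)$ into a single $R$-equivalence class.

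We say that a morphism $f:U\to S$ is \emph{liftable} if $f\in\nu(\Gamma(k(U)))$. The fibre of $\nu$ over $f$ is then a generically trivial $H$-torsor on $U$. Such a torsor is trivial over a regular semilocal domain containing an infinite field \cite[Theorem 1]{FP}. Hence $f$ lifts to $\Gamma$ on a neighbourhood of any finite set of points of $U$. In particular, the pull-back of $f$ by any morphism $U'\to U$ is liftable.

For $u,u'\in U(k)$, choose a lift $\gamma$ of $f$ defined at $u$ and $u'$, and put
$$
\TT_f(u,u')=\gamma(u')\gamma(u)^{-1}\in M(k).
$$
Two lifts differ by a map to $H$, so that this \emph{transport} does not depend on $\gamma$. It satisfies $\nu(\TT_f(u,u'))=f(u')/f(u)$.

\begin{slemma}\label{lem_transport}
Let $f,f':U\to S$ be liftable.

\sm
\noindent (1) We have $\TT_f(u,u'')=\TT_f(u,u')\,\TT_f(u',u'')$ and $\TT_{ff'}=\TT_f\TT_{f'}$. If $f$ is constant, then $\TT_f=1$.

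\sm
\noindent (2) For a morphism $p:U'\to U$, we have $\TT_{f\circ p}(u,u')=\TT_f(p(u),p(u'))$.

\sm
\noindent (3) If $U$ is a group and $f$ is a homomorphism, then $u\mapsto\TT_f(1,u)$ is a homomorphism $U(k)\to M(k)$.
\end{slemma}

\begin{proof}
For (1) and (2), choose lifts defined at all the points involved. A liftable constant has a constant lift, obtained by evaluating a lift at a $k$-point. For (3), apply (2) to the translation by $u$. This gives $\TT_f(u,uu')=\TT_{f(u)f}(1,u')=\TT_f(1,u')$.
\end{proof}

\section{Clifford groups}\label{sec_clifford}

Let $(A,\sigma)$ be a central simple $k$-algebra of degree $\geq 3$ with an orthogonal involution. Let $\Gamma$ be its special Clifford group and put $H=\Spin(A,\sigma)$. We have exact sequences \cite[\S 23]{KMRT}
$$
1\to\GG_m\to\Gamma\to\mathrm O^+(A,\sigma)\to1,\qquad
1\to H\to\Gamma\xrightarrow{\ \nu\ }\GG_m\to1,
$$
and $\nu(c)=c^2$ for a scalar $c$. The first sequence shows that $\Gamma$ is rational, so that Section \ref{sec_transport} applies.

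A field extension $K/k$ is called \emph{admissible} if $A_K$ is split and $\sigma_K$ is isotropic. This means that the involution variety of $(A,\sigma)$, which is projective, has a $K$-point. Everything below applies equally over any extension of $k$.

\subsection{Generators}

\begin{slemma}\label{lem_gen}
(1) For $\gamma\in\Gamma(k)$, the elements $\gamma^2$ and $\nu(\gamma)$ (a scalar) have the same class in $M(k)$. In particular $H(k)/R$ is killed by $2$.

\sm
\noindent (2) If $k$ is admissible, then $\nu:M(k)\to k^\times$ is bijective.

\sm
\noindent (3) Every class in $M(k)$ has a representative $c\,\rho(x)$ of the following form. Here $c\in k^\times$, $E$ is a product of admissible finite separable extensions of $k$, $x\in E^\times$, and $\rho:R_{E/k}\GG_m\to\Gamma$ is a homomorphism such that $\nu\circ\rho=N_{E/k}$.

\sm
\noindent (4) For every finite extension $K/k$, we have $N_{K/k}\,\nu(\Gamma(K))\subset\nu(\Gamma(k))$.
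\end{slemma}

\begin{proof}
(1) The map $\gamma\mapsto\gamma^2\nu(\gamma)^{-1}$ sends the rational group $\Gamma$ to $H$, and it sends $1$ to $1$.

\sm
\noindent (2) For an isotropic quadratic form, every scalar is a spinor norm. Moreover the $k$-points of its spinor group are generated by those of unipotent radicals, hence are $R$-trivial (see \cite{G2}).

\sm
\noindent (3) Since $RH(k)$ is dense in $H$, we can choose a representative $\gamma$ whose image $u\in\mathrm O^+(A,\sigma)(k)$ has a separable reduced characteristic polynomial. The eigenvalues of $u$ are $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$, with $\lambda_i^2\neq1$, together with $1$ if the degree is odd. Let $E$ be the factor of the \'etale algebra $k[u]$ corresponding to the $\lambda_i^{\pm1}$. Over each field factor of $E$, the element $u$ has a simple eigenvalue with an isotropic eigenline. These fields are therefore admissible.

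The involution $\sigma$ acts on $E$ by exchanging $\lambda_i$ and $\lambda_i^{-1}$. We claim that the homomorphism $R_{E/k}\GG_m\to\mathrm O^+(A,\sigma)$, $x\mapsto x/\sigma(x)$, has a unique lift $\rho$ with $\nu\circ\rho=N_{E/k}$. Uniqueness holds because two lifts differ by a character whose square is trivial. It is then enough to check existence over a separable closure. Let $e,e'$ be eigenvectors for a pair of inverse eigenvalues, scaled so that $ee'+e'e=1$ in the Clifford algebra. The cocharacter $t\mapsto t\,ee'+e'e$ acts by $t$ on $e$, by $t^{-1}$ on $e'$ and trivially on their orthogonal, and its image under $\nu$ is $t$. The product of these cocharacters is the desired lift.

By Hilbert's theorem 90, $u$ is the image of some $x\in E^\times$. Thus $\gamma\in k^\times\rho(x)$.

\sm
\noindent (4) Suppose that $K/k$ is separable. We apply the norm principle for $R$-trivial elements (\cite[Th\'eor\`eme A]{G1}, \cite{M1}) to the isogeny $H\to\mathrm O^+(A,\sigma)$. It says that $N_{K/k}$ maps spinor norms of $R$-trivial elements to spinor norms. As $\mathrm O^+(A,\sigma)$ is rational, this is (4).

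In general, (3) shows that $\nu(\Gamma(K))$ is generated by squares and by norms from admissible finite extensions $K'/K$. Let $K''$ be the separable closure of $k$ in $K'$. The degree $[K':K'']$ is odd, so $K''$ splits $A$ and is admissible by Springer's theorem. By (2) and the separable case, we get $N_{K'/k}(K'^\times)\subset N_{K''/k}(K''^\times)\subset\nu(\Gamma(k))$.
\end{proof}

\subsection{Transfers}

Let $K/k$ be a finite extension. The group $U=R_{K/k}\Gamma_K$ is rational. The character $f=N_{K/k}\circ\nu$ is liftable, by Lemma \ref{lem_gen}.(4) applied over $k(U)$. Hence $\gamma\mapsto\TT_f(1,\gamma)$ is a homomorphism $\Gamma(K)\to M(k)$. It kills $RH(K)$, since $f=1$ along any path in $R_{K/k}H_K$. We obtain a homomorphism
$$
\tr_{K/k}:M(K)\to M(k),\qquad \nu\circ\tr_{K/k}=N_{K/k}\circ\nu .
$$
The restriction of $f$ to $\Gamma\subset U$ has the lift $\gamma\mapsto\gamma^{[K:k]}$. Therefore $\tr_{K/k}(\gamma)=\gamma^{[K:k]}$ for $\gamma\in\Gamma(k)$. Together with Lemma \ref{lem_gen}.(1), this shows that
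\begin{equation}\label{odd}
H(k)/R\to H(K)/R\quad\text{is injective when $[K:k]$ is odd.}
\end{equation}

Next let $B$ be a finite commutative $k$-algebra whose residue fields $K_i$ are admissible. Let $m_i$ be the lengths of its local factors. The character $N_{B/k}=\prod N_{K_i/k}^{m_i}$ of the unit group of $B$ is liftable, by Lemma \ref{lem_gen}.(2) and (4). We define a homomorphism
$$
\beta_{B/k}:B^\times\to M(k),\qquad \beta_{B/k}(b)=\TT_{N_{B/k}}(1,b).
$$
It satisfies $\nu\circ\beta_{B/k}=N_{B/k}$.

\begin{slemma}\label{lem_beta}
(1) We have $\beta_{B/k}(b)=\prod\beta_{K_i/k}(b_i)^{m_i}$, where $b_i$ is the image of $b$ in $K_i$.

\sm
\noindent (2) The group $M(k)$ is generated by the scalars and by the images of the $\beta_{K/k}$, for $K/k$ finite and admissible.

\sm
\noindent (3) Let $K'\supset K\supset k$ be finite extensions, with $K'$ admissible. Then $\beta_{K'/k}=\tr_{K/k}\circ\beta_{K'/K}$. If $K$ is admissible, then also $\beta_{K'/k}=\beta_{K/k}\circ N_{K'/K}$.
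\end{slemma}

\begin{proof}
Part (1) and the last assertion of (3) follow from Lemma \ref{lem_transport}. In Lemma \ref{lem_gen}.(3), the map $\rho$ is a lift of $N_{E/k}$. Hence $\rho(x)=\beta_{E/k}(x)$ in $M(k)$, and (2) follows.

Let $e\in K'^\times$ and put $e_t=1+t(e-1)$. Choose an open subset $V\subset\AA^1_k$ containing $0$ and $1$, and a lift $\gamma\in\Gamma(V_K)$ of $N_{K'/K}(e_t)$. Then $\beta_{K'/K}(e)=\gamma(1)\gamma(0)^{-1}$. View $\gamma$ as a morphism $V\to R_{K/k}\Gamma_K$. Lemma \ref{lem_transport} gives
$$
\tr_{K/k}\bigl(\gamma(1)\gamma(0)^{-1}\bigr)=\TT_{N_{K'/k}(e_t)}(0,1)=\beta_{K'/k}(e).\qedhere
$$
\end{proof}

\subsection{A reciprocity law}

Let $Y$ be a regular proper integral curve over $k$ whose function field is admissible. By the valuative criterion of properness, $k(y)$ is admissible for each closed point $y$. We write $\beta_y=\beta_{k(y)/k}$, and $\partial_y:K_2(k(Y))\to k(y)^\times$ for the tame symbol.

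\begin{sproposition}\label{prop_rec}
For every $\alpha\in K_2(k(Y))$, we have $\prod_y\beta_y(\partial_y\alpha)=1$.
\end{sproposition}

\begin{proof}
Let $\delta(f,g)$ be this product for $\alpha=\{f,g\}$. It is bimultiplicative. By Weil's reciprocity law it lies in $H(k)/R$, so it is killed by $2$.

\sm
\noindent{\it First case: the divisors of $f$ and $g$ have disjoint supports.}
We may assume that $f$ is not constant, since $f$ is a quotient of two non-constant functions satisfying the same hypothesis. Then $f:Y\to\PP^1$ is finite and flat. Let $t$ be the coordinate on $\PP^1$. Let $V\subset\PP^1$ be the complement of the point $1$ and of the image of the support of $g$. It contains $0$ and $\infty$.

The algebra $B=\mathcal O(f^{-1}V)$ is free over $\mathcal O(V)$. Its units are represented by an open subset $U$ of some $V\times\AA^d$. The norm $N:U\to\GG_m$ is liftable, since generically it is a norm from a field containing $k(Y)$. The units $1$ and $g$ are sections of $U\to V$, and the transport along the section $1$ is trivial. Apply Lemma \ref{lem_transport} to these two sections and to the fibres $B_0$ and $B_\infty$. Using Lemma \ref{lem_beta}.(1), we obtain
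$$
\TT_{N(g)}(\infty,0)=\beta_{B_0/k}(g)\,\beta_{B_\infty/k}(g)^{-1}=\prod_{v_y(f)\neq0}\beta_y(g(y))^{v_y(f)}.
$$
On the other hand, a comparison of divisors on $\PP^1$ gives
$$
N(g)=c\prod_{v_y(g)\neq0}N_{k(y)/k}\Bigl(\frac{t-f(y)}{t-1}\Bigr)^{v_y(g)},\qquad c\in k^\times .
$$
Each factor of the product is liftable, hence so is $c$. The function $(t-f(y))/(t-1)$ takes the value $1$ at $\infty$ and the value $f(y)$ at $0$. It follows that
$$
\TT_{N(g)}(\infty,0)=\prod_{v_y(g)\neq0}\beta_y(f(y))^{v_y(g)}.
$$
The equality of the two expressions means that $\delta(f,g)=1$.

\sm
\noindent{\it General case.}
For a closed point $y$, choose uniformizers $\pi,\pi'$ at $y$ whose divisors meet only at $y$, and put $r_y=\delta(\pi,\pi')$. This does not depend on the choice. Indeed, given a second pair $\varpi,\varpi'$, take a uniformizer $\pi''$ at $y$ which is a unit at all other points of the four divisors. The first case gives
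$$
\delta(\pi,\pi')=\delta(\pi,\pi'')=\delta(\varpi,\pi'')=\delta(\varpi,\varpi').
$$

Let $Z$ be the union of the supports of $f$ and $g$. For $y\in Z$, choose a uniformizer $\pi_y$ at $y$ which is a unit at the other points of $Z$. The first case gives $\delta(f,g)=\prod_{y\in Z}\delta(\pi_y,g)^{v_y(f)}$ and $\delta(\pi_y,g)=r_y^{v_y(g)}$. Thus
$$
\delta(f,g)=\prod_y r_y^{\,v_y(f)v_y(g)}.
$$
By Riemann--Roch, there is a function $h$ with polar divisor $y+2mz$, for a closed point $z\neq y$ and $m$ large. The Steinberg relation gives $1=\delta(h,1-h)=r_y\,r_z^{4m^2}=r_y$. Hence $\delta=1$.
\end{proof}

\section{Case of fields of dimension $\leq 2$}

We keep the notation of Section \ref{sec_clifford}.

\subsection{Norms}

By Merkurjev's theorem, $A$ is Brauer equivalent to a product of quaternion algebras. Also, if $\cd_2(K)<n$, then all $n$-fold Pfister forms over $K$ are hyperbolic, by the Milnor conjecture \cite{OVV} and the Arason--Pfister theorem.

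\begin{slemma}\label{lem_norms}
Let $j\in\{1,2\}$ and let $K/k$ be a field extension with $\cd_2(K)\leq j+1$.

\sm
\noindent (1) For every quaternion $K$-algebra $Q$, the group $K_j(K)$ is generated by norms from extensions of degree $\leq2$ which split $Q$.

\sm
\noindent (2) The group $K_j(K)$ is generated by norms from admissible finite extensions of $K$.
\end{slemma}

\begin{proof}
(1) We may assume that $Q$ is a division algebra. Let $n_Q$ be its norm form. Each element of $\Nrd(Q^\times)$ is a norm from a maximal subfield of $Q$. If $j=1$, the form $n_Q\otimes\langle1,-f\rangle$ is hyperbolic for all $f\in K^\times$. Thus $f\in\Nrd(Q^\times)$.

Let $j=2$, and let $J\subset K_2(K)$ be generated by the symbols with one entry in $\Nrd(Q^\times)$. By the projection formula, it is enough to show that $J$ contains every symbol $\{f,g\}$. The form $n_Q\otimes\langle1,-f,-g\rangle$ is a subform of dimension $12$ of a hyperbolic form of dimension $16$, so it is isotropic. Hence $z=fx+gy$ with $x,y,z\in\Nrd(Q)$, and at most one of $x,y,z$ is zero. If none is zero, the relation $\{fx/z,gy/z\}=0$ shows that $\{f,g\}\in J$. Otherwise one of $g$, $f$, $-g/f$ lies in $\Nrd(Q^\times)$. We reach the same conclusion, using $\{f,-f\}=0$ in the last case.

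\sm
\noindent (2) The hypothesis on $K$ passes to finite extensions. Applying (1) successively to the quaternion factors of the class of $A$, we reduce to the case where $A_K$ is split. Then $\sigma_K$ is adjoint to a quadratic form. Apply (1) to the quaternion algebra attached to a ternary subform.
\end{proof}

\subsection{Descent along a conic}

\begin{sproposition}\label{prop_conic}
Assume that $\cd_2(k)\leq2$. Let $C$ be a smooth projective conic over $k$. If $H(k(y))/R=1$ for every closed point $y$ of $C$, then $H(k)/R=1$.
\end{sproposition}

\begin{proof}
Let $K/k$ be finite. By Lemma \ref{lem_norms}.(2), the images of the $\beta_{K'/K}$, for $K'/K$ finite and admissible, generate a subgroup of $M(K)$ which maps onto $K^\times$ under $\nu$. By Lemma \ref{lem_gen}.(1), this subgroup contains the scalars. By Lemma \ref{lem_beta}.(2), it is the whole of $M(K)$.

In particular, $\nu:M(k(y))\to k(y)^\times$ is bijective for each closed point $y$ of $C$. We define
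$$
\Phi:\bigoplus_{y\in C}k(y)^\times\to M(k),\qquad (e_y)\mapsto\prod_y\tr_{k(y)/k}\bigl(\nu^{-1}(e_y)\bigr).
$$
Then $\nu\circ\Phi$ is the product of the norm maps. If $K$ is an admissible finite extension of $k(y)$, Lemma \ref{lem_beta}.(3) gives
\begin{equation}\label{phi}
\Phi\bigl(N_{K/k(y)}(e)\bigr)=\beta_{K/k}(e)\qquad(e\in K^\times).
\end{equation}

We claim that $\Phi$ is onto. Consider a generator $\beta_{K/k}(e)$ of $M(k)$. By Lemma \ref{lem_norms}.(1), $e$ is a product of norms from finite extensions $K'/K$ with $C(K')\neq\emptyset$. By Lemma \ref{lem_beta}.(3), we may thus assume that $C(K)\neq\emptyset$. Then $K$ contains some $k(y)$, and \eqref{phi} proves the claim.

Now let $\xi\in H(k)/R$ and write $\xi=\Phi(z)$. The product of the norms of the components of $z$ is $\nu(\xi)=1$. By a theorem of Suslin \cite[Theorem 45.1]{EKM}, the sequence
$$
K_2(k(C))\xrightarrow{\ \partial\ }\bigoplus_{y\in C}k(y)^\times\xrightarrow{\ N\ }k^\times
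$$
is exact. So $z=\partial\alpha$ for some $\alpha\in K_2(k(C))$.

We have $\cd_2(k(C))\leq3$. By Lemma \ref{lem_norms}.(2), we can write $\alpha=\sum_iN_{k(Y_i)/k(C)}(\alpha_i)$, where each $Y_i$ is a regular curve, finite over $C$, with admissible function field. The compatibility of residues with norms gives
$$
\partial_y\alpha=\prod_i\ \prod_{w\in Y_i,\ w\mapsto y}N_{k(w)/k(y)}(\partial_w\alpha_i).
$$
Applying \eqref{phi} and then Proposition \ref{prop_rec}, we conclude that
$$
\xi=\Phi(\partial\alpha)=\prod_i\prod_{w\in Y_i}\beta_w(\partial_w\alpha_i)=1.\qedhere
$$
\end{proof}

\begin{stheorem}\label{thm_spin}
Let $k$ be a field of characteristic $\neq2$ such that $\cd_2(k)\leq2$. Let $(A,\sigma)$ be a central simple $k$-algebra of degree $\geq3$ with an orthogonal involution. Then $\Spin(A,\sigma)(k)/R=1$.
\end{stheorem}

\begin{proof}
Write the Brauer class of $A$ as that of $Q_1\otimes\dots\otimes Q_m$, where the $Q_i$ are quaternion algebras. We argue by induction on $m$, for all fields $k$ at once.

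If $m=0$, then $\sigma$ is adjoint to a quadratic form. Let $C$ be the conic of a ternary subform. Its closed points have admissible residue fields, so Lemma \ref{lem_gen}.(2) and Proposition \ref{prop_conic} apply.

If $m\geq1$, let $C$ be the conic of $Q_m$. For each closed point $y$ of $C$, the field $k(y)$ splits $Q_m$ and has cohomological $2$-dimension $\leq2$. By induction $H(k(y))/R=1$, and Proposition \ref{prop_conic} applies again.
\end{proof}

\subsection{Application to flasque resolutions}

\begin{scorollary}\label{cor_flasque}
Assume that $\mathrm{char}(k)\neq2$ and that the separable dimension $\scd_l(k)$ is $\leq2$ for all primes $l$. Let $G$ be a semisimple $k$-group. Assume that each almost $k$-simple factor of $G$ is of classical type or is isotropic.

\sm
\noindent (1) If $G$ is simply connected, then $G(k)/R=1$.

\sm
\noindent (2) For every flasque resolution $1\to F\to\widetilde G\to G\to1$, the map $G(k)/R\to H^1(k,F)$ is an isomorphism.
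\end{scorollary}

\begin{proof}
(1) By Weil restriction we may assume that $G$ is absolutely almost simple. The isotropic case is the main theorem of \cite{Ce}. Groups of type $C$ are rational. Theorem \ref{thm_spin} covers types $B$ and $D$. In type $A$, the group $G(k)/R$ is the reduced Whitehead group, or the reduced unitary Whitehead group, of the underlying division algebra \cite{V,CM1}. It therefore equals $G'(k)/R$ for an isotropic simply connected group $G'$, and this vanishes.

\sm
\noindent (2) Apply (1) to $D\widetilde G$ in the exact sequence \eqref{seq}.
\end{proof}

\section{Commutators}

The field $k$ is now arbitrary, of characteristic $\neq2$. For a semisimple simply connected $k$-group $H$, the commutator map $(x,y)\mapsto xyx^{-1}y^{-1}$ factors through a morphism
$$
c:H^{ad}\times H^{ad}\to H .
$$
The class of $c(x,y)$ in $H(k)/R$ depends only on the classes of $x$ and $y$ in $H^{ad}(k)/R$. We say that $H$ has \emph{property (C)} if $c(x,y)\in RH(k)$ for all $x,y\in H^{ad}(k)$. This holds if $H$ or $H^{ad}$ is rational, hence in types ${}^1\!A$, $B$ and $C$.

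\subsection{Unitary groups}

\begin{sproposition}\label{prop_unitary}
Let $(B,\tau)$ be a central simple algebra with a unitary involution, whose centre $L$ is a quadratic field extension of $k$. Then $H=\mathrm{SU}(B,\tau)$ has property (C).
\end{sproposition}

\begin{proof}
We apply Section \ref{sec_transport} with $\Gamma=\mathrm U(B,\tau)$, $S=R^1_{L/k}\GG_m$ and $\nu=\Nrd$. Let $U$ be the $k$-group of units of $B$, and define a homomorphism $f:U\to S$ by $f(b)=\Nrd(b)/\tau(\Nrd(b))$.

We check that $f$ is liftable. For $b$ in a Zariski neighbourhood of $1$, the linear equation $sb+\tau(b)s=2$ has a unique symmetric solution $s$, and $s$ is invertible. Then $sb=1+y$ with $\tau(y)=-y$. The element $(1+y)(1-y)^{-1}$ is unitary. Its reduced norm is $f(b)$, because $\Nrd(s)$ is fixed by $\tau$.

By Lemma \ref{lem_transport}.(3), the map $\psi(b)=\TT_f(1,b)$ is a homomorphism $B^\times\to M(k)$. Let $g\in B^\times$ be a similitude, so that $\tau(g)g=\mu(g)\in k^\times$. The commutative algebra $L[g]$ is stable under $\tau$. On its units, $f$ has the lift $x\mapsto x\,\tau(x)^{-1}$. Hence $\psi(g)$ is the class of $g^2/\mu(g)$.

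For two similitudes $g$ and $h$, the equality $\psi(gh)=\psi(g)\psi(h)$ now says that
$$
(gh)^2(g^2h^2)^{-1}=g\,(hgh^{-1}g^{-1})\,g^{-1}
$$
lies in $RH(k)$. Conjugation by $g$ preserves $RH(k)$, so $hgh^{-1}g^{-1}\in RH(k)$. Finally, every element of $H^{ad}(k)$ comes from a similitude, by Hilbert's theorem 90.
\end{proof}

\subsection{Spinor groups of even rank}

\begin{sproposition}\label{prop_even}
If $A$ has degree $2n$ with $n$ even, then $H=\Spin(A,\sigma)$ has property (C).
\end{sproposition}

\begin{proof}
The centre of $H$ is killed by $2$, so squaring induces a morphism $\sq:H^{ad}\to H$. We have
$$
\sq(xy)={}^xc(y,x)\,\sq(x)\,\sq(y).
$$
It is therefore enough to show that $\sq(x)\in RH(k)$ for each $x\in H^{ad}(k)$. Since $RH^{ad}(k)$ is dense, we may assume that $x$ is regular semisimple. Then $x\in T^{ad}(k)$ for a maximal $k$-torus $T$ of $H$.

The Galois group acts on the roots $\pm e_i\pm e_j$ by signed permutations. The number of partitions of $\{1,\dots,n\}$ into pairs is odd. So one of these partitions is stable over a separable extension $K/k$ of odd degree. The roots $\pm e_i\pm e_j$ attached to its pairs form a Galois stable set $\{\pm\alpha_1,\dots,\pm\alpha_n\}$, in which the $\alpha_i$ are mutually orthogonal.

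Let $T_0$ be the $K$-torus with cocharacter lattice $\bigoplus\mathbb Z\alpha_i^\vee$. The Galois group permutes this basis up to sign. Hence $T_0$ is a product of Weil restrictions of one-dimensional tori, and it is $K$-rational. Every cocharacter $\lambda$ of $T^{ad}$ satisfies
$$
2\lambda=\sum_i\langle\alpha_i,\lambda\rangle\,\alpha_i^\vee .
$$
It follows that $\sq:T^{ad}_K\to T_K$ factors through $T_0$. Thus $\sq(x)\in RH(K)$, and \eqref{odd} shows that $\sq(x)\in RH(k)$.
\end{proof}

\subsection{Quadratic forms}

The following argument is the analogue, for the split algebra $k\times k$, of the proof of \cite[Theorem 1.2]{Sc}.

\begin{sproposition}\label{prop_split}
If $(V,q)$ is a nondegenerate quadratic space of dimension $2n\geq4$, then $H=\Spin(q)$ has property (C).
\end{sproposition}

\begin{proof}
Two elements of $H^{ad}(k)$ come from proper similitudes $g_1,g_2$. Let $\mu_1,\mu_2$ be their multipliers. Since $\mathrm{SO}(q)$ is rational, we may replace each $g_i$ by any proper similitude with the same multiplier. If one of the $\mu_i$ is a square, we can take $g_i$ scalar and we are done. Otherwise, it is enough to find a torus of $\mathrm{GO}^+(q)$ containing $k$-points with multipliers $\mu_1$ and $\mu_2$, because $c$ is trivial on the square of any torus of $H^{ad}$.

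Write $*$ for the adjoint involution. There exist $a_i\in\mathrm{End}(V)$ with $a_i^*=a_i$, $a_i^2=\mu_i$ and characteristic polynomial $(t^2-\mu_i)^n$ \cite[Lemma 5.1]{Sc}. Put $P=a_1a_2$, so that $P^*=\mu_1\mu_2P^{-1}$.

After conjugating $a_2$ by an element of $\mathrm{SO}(q)(k)$, we may assume that the characteristic polynomial of $P$ is separable and prime to $t^2-\mu_1\mu_2$. Indeed, this condition is open and $\mathrm{SO}(q)(k)$ is dense, so it suffices to satisfy it over $\overline k$. There, $a_i$ is determined up to conjugation by $\mathrm{SO}(q)$ by the properties listed above. On the $j$-th of $n$ orthogonal hyperbolic planes, we take
$$
a_1=\sqrt{\mu_1}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
a_2=\sqrt{\mu_2}\begin{pmatrix}0&t_j\\t_j^{-1}&0\end{pmatrix},
$$
with general $t_j$.

The algebra $E=k[P]$ is then \'etale, stable under $*$ and equal to its own centralizer. The group $\{z\in R_{E/k}\GG_m : z^*z\in\GG_m\}$ is a torus of $\mathrm{GO}^+(q)$. Identify $V$ with $E$ as an $E$-module. The polar form of $q$ becomes $(x,y)\mapsto\ell(x^*y)$ for a linear form $\ell$. By its symmetry, $r:x\mapsto x^*$ is an isometry.

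Conjugation by each of $r$, $a_1$, $a_2$ sends $P$ to $P^*$. Hence $a_ir$ commutes with $P$ and belongs to $E$. It has multiplier $\mu_i$, as required.
\end{proof}

\subsection{Reductive groups}

\begin{stheorem}\label{thm_comm}
Let $k$ be a field of characteristic $\neq2$ and let $G$ be a reductive $k$-group of classical type. Write the simply connected cover of $DG$ as $G^{sc}=\prod R_{k_i/k}H_i$, with each $H_i$ absolutely almost simple over $k_i$.

\sm
\noindent (1) The commutator subgroup of $G(k)/R$ is central and killed by $2$.

\sm
\noindent (2) Assume that no $H_i$ is of the form $\Spin(A,\sigma)$ with $A$ of index $2$ and of degree $2n$, where $n\geq5$ is odd. Then $G(k)/R$ is commutative.
\end{stheorem}

\begin{proof}
The commutator map of $G$ is the composite
$$
G\times G\to G^{ad}\times G^{ad}\xrightarrow{\ c\ }G^{sc}\to G,
$$
and $c$ is the product of the Weil restrictions of the corresponding maps for the $H_i$.

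An algebra of degree $2n$ with $n$ odd and with an orthogonal involution has index $\leq2$. Also $D_3=A_3$. So Propositions \ref{prop_unitary}, \ref{prop_even} and \ref{prop_split}, together with the rational cases, show that every $H_i$ has property (C), except perhaps those excluded in (2). This proves (2).

In general, the commutator subgroup of $G(k)/R$ is contained in the image of the product of the groups $H_i(k_i)/R$, taken over the excluded factors. This product is killed by $2$, by Lemma \ref{lem_gen}.(1). For such a factor, the map $H_i\to H_i^{ad}$ factors through the rational group $\mathrm O^+(A,\sigma)$. Every $h\in H_i(k_i)$ thus has an $R$-trivial image $\overline h$ in $H_i^{ad}(k_i)$, and $c(\overline h,y)$ is $R$-trivial for all $y\in H_i^{ad}(k_i)$. Hence the image of $H_i(k_i)/R$ is central in $G(k)/R$. This proves (1).
\end{proof}

\begin{sremark}{\rm
The root systems $D_4$, $E_7$ and $E_8$ contain respectively $3$, $135$ and $2025$ sets $\{\pm\alpha_1,\dots,\pm\alpha_n\}$ of mutually orthogonal roots, where $n$ is the rank. These numbers are odd. The proof of Proposition \ref{prop_even} therefore shows that, in these types and including trialitarian $D_4$, each $c(x,y)$ becomes $R$-trivial over an extension of odd degree. We lack an analogue of \eqref{odd} for these groups. The absence of transfers is also what prevents us from applying Proposition \ref{prop_conic} to them.}
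\end{sremark}

\begin{thebibliography}{KMRT}

\bibitem[Ce]{Ce} K. \v Cesnavi\v cius, {\it Kneser--Tits over fields of cohomological dimension $\leq2$}, with an appendix by A. Bouthier and F. Scavia, arXiv:2611.27803.

\bibitem[CM1]{CM1} V. Chernousov and A. Merkurjev, {\it $R$-equivalence and special unitary groups}, J. Algebra {\bf 209} (1998), 175--198.

\bibitem[CM2]{CM2} V. Chernousov and A. Merkurjev, {\it $R$-equivalence in spinor groups}, J. Amer. Math. Soc. {\bf 14} (2001), 509--534.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, {\it R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. {\bf 618} (2008), 77--133.

\bibitem[CTGP]{CTGP} J.-L. Colliot-Th\'el\`ene, P. Gille and R. Parimala, {\it Arithmetic of linear algebraic groups over $2$-dimensional geometric fields}, Duke Math. J. {\bf 121} (2004), 285--341.

\bibitem[EKM]{EKM} R. Elman, N. Karpenko and A. Merkurjev, {\it The algebraic and geometric theory of quadratic forms}, AMS Colloquium Publications {\bf 56}, 2008.

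\bibitem[FP]{FP} R. Fedorov and I. Panin, {\it A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES {\bf 122} (2015), 169--193.

\bibitem[G1]{G1} P. Gille, {\it La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ. Math. IH\'ES {\bf 86} (1997), 199--235.

\bibitem[G2]{G2} P. Gille, {\it Le probl\`eme de Kneser--Tits}, Ast\'erisque {\bf 326} (2009), 39--81.

\bibitem[G3]{G3} P. Gille, {\it Groupes alg\'ebriques semi-simples en dimension cohomologique $\leq2$}, Lecture Notes in Mathematics {\bf 2238}, Springer, 2019.

\bibitem[G4]{G4} P. Gille, {\it Flasque resolutions of linear reductive group schemes}, arXiv:2610.03781.

\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, {\it The book of involutions}, AMS Colloquium Publications {\bf 44}, 1998.

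\bibitem[M1]{M1} A. Merkurjev, {\it The norm principle for algebraic groups}, St. Petersburg Math. J. {\bf 7} (1996), 243--264.

\bibitem[M2]{M2} A. Merkurjev, {\it $R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ. Math. IH\'ES {\bf 84} (1996), 189--213.

\bibitem[OVV]{OVV} D. Orlov, A. Vishik and V. Voevodsky, {\it An exact sequence for $K_*^M/2$ with applications to quadratic forms}, Ann. of Math. {\bf 165} (2007), 1--13.

\bibitem[Sc]{Sc} F. Scavia, {\it The norm principle for extended Clifford groups}, arXiv:2609.30607.

\bibitem[V]{V} V. E. Voskresenski\u\i, {\it Algebraic groups and their birational invariants}, Translations of Mathematical Monographs {\bf 179}, AMS, 1998.

\end{thebibliography}

\end{document}
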